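# Vertex Multicut and Colourful Components in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Vertex Multicut problem asks whether given pairs of vertices in an $n$-vertex graph can be separated by deleting at most $k$ vertices. It contains Edge Multicut and Colourful Components, and the fastest published algorithm takes $k^{O(k)}n^{O(1)}$ time. We give a randomized algorithm that takes $2^{O(k)}n^{O(1)}$ time. Our main tool is a shadow removal procedure for vertex cuts in undirected graphs with success probability $2^{-O(k)}$, which is best possible.

## 1 Introduction

A standard model in comparative genomics has one vertex for each gene, coloured by its species, and an edge between any two similar genes. A graph is *colourful* if no component contains two vertices of the same colour. Zheng et al. [17] proposed to recover families of orthologous genes by discarding edges until the graph is colourful.

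> **Colourful Components**
> *Instance:* A vertex-coloured graph $G$ and an integer $k$.
> *Question:* Is there a set of at most $k$ edges whose deletion makes $G$ colourful?

If the unreliable data are genes rather than similarities, then one deletes vertices instead. This leads to one of the central problems of parameterized complexity.

> **Vertex Multicut**
> *Instance:* A graph $G$, a set of pairs of vertices called *requests*, and an integer $k$.
> *Question:* Is there a *multicut* of size at most $k$, that is, a set $X$ of vertices such that no component of $G-X$ contains a request?

Making a graph colourful by deleting $k$ vertices is equivalent to Vertex Multicut. In one direction, the requests are the like-coloured pairs. In the other, we replace each request by $k+1$ like-coloured pairs of pendant vertices. The edge version, Edge Multicut, is equivalent to Colourful Components in the same way, and it reduces to Vertex Multicut with the same $k$ (see [8]). The vertex version has an additional difficulty.

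**Example 1.** Deleting $k$ edges creates at most $k$ new components. In contrast, take a set $X$ of $k$ vertices and add, for each non-empty $B\subseteq X$, a vertex with neighbourhood $B$. Deleting $X$ cuts off $2^k-1$ components with distinct neighbourhoods, far too many to guess one at a time.

### 1.1 Known Results

Bulteau et al. [4] proved that Colourful Components is NP-complete on trees of maximum degree 6, and FPT when parameterized by treewidth plus the number of colours. Chlebíková and Dallard [7] lowered the degree to 3. The number of deletions was studied by Bruckner et al.

**Theorem 2 ([3]).** *Colourful Components is FPT when parameterized by $k$ plus the number of colours.*

The number of colours can be dropped, because Marx and Razgon [15] and Bousquet, Daligault and Thomassé [2] proved that Vertex Multicut is FPT in $k$. The algorithm of [15] takes $2^{O(k^3)}n^{O(1)}$ time. Lokshtanov et al. [13] reached $2^{O(k)}n^{O(1)}$ time for a 2-approximation, and Anand et al. [1] obtained an almost-linear dependence on the input size for Edge Multicut. The best published dependence on $k$, for either version, is due to Chu et al.

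**Theorem 3 ([8]).** *Vertex Multicut can be solved in $k^{O(k)}n^{O(1)}$ time.*

The main step in [8, 15] is *shadow removal*. A *rooted graph* is a graph with a set of distinguished vertices, called *sinks*. The *shadow* of a sink-free set $X$ is the union of the sink-free components of $G-X$. The set $X$ is *closest* if
$$|X\cap R|<|N(R)\setminus X|\quad\text{for every sink-free set $R$ that meets $X$.}$$
Informally, moving $X$ towards the sinks makes it larger. The task is to sample a set that contains an unknown closest set of size at most $k$ and avoids its shadow. The success probability was $2^{-O(k^3)}$ in [15], and was raised to $2^{-O(k^2)}$ by Chitnis et al. [6] and to $k^{-O(k)}$ in [8].

### 1.2 Our Aims and Results

Chu et al. [8] ask whether their shadow removal bound can be improved, and whether Edge Multicut has a single-exponential algorithm. Our aims are:

1. to determine the right bound for shadow removal in undirected graphs (Section 3); and
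2. to obtain a single-exponential algorithm for the more general vertex problem (Section 4).

**Theorem 4.** *Given a rooted graph and an integer $k$, we can sample in $2^{O(k)}n^{O(1)}$ time a set $J$ with the following property. For every closest set $X$ of size at most $k$, with probability $2^{-O(k)}$ the set $J$ contains $X$ and avoids the shadow of $X$.*

This probability is optimal up to the constant in the exponent. Take $k/2$ copies of the complete binary tree of depth 2, with the leaves as sinks. Choosing in each copy either the root or its two children gives $2^{k/2}$ closest sets, and no $J$ serves two of them.

**Theorem 5.** *Vertex Multicut has a randomized $2^{O(k)}n^{O(1)}$-time algorithm. It rejects every no-instance and finds a solution of a yes-instance with probability at least $2/3$.*

**Corollary 6.** *The same holds for Edge Multicut, for Colourful Components and for its vertex deletion version, with any number of colours.*

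The case in which the requests are the edges of $G$ is Vertex Cover, so an improvement of Theorem 5 to $2^{o(k)}$ would also apply to that problem.

We keep the framework of Marx and Razgon [15]. Besides shadow removal, it has two steps that cost $k^{O(k)}$ in [8]: guessing a partition of the terminals, and reducing to components with at most two terminal neighbours. Lemma 12 performs both at a cost of $2^{O(k)}$.

## 2 Preliminaries

Graphs are undirected. We write $N(R)$ and $N[R]$ for the open and closed neighbourhoods of a vertex set $R$. We use two standard inequalities, which can be checked one vertex at a time:
$$|N(A\cap B)|+|N(A\cup B)|\le |N(A)|+|N(B)|,\tag{1}$$
$$|N(A\setminus N[B])|+|N(B\setminus N[A])|\le |N(A)|+|N(B)|.\tag{2}$$

A *region* of a rooted graph is a non-empty connected sink-free set $R$. Its *cost* is $|N(R)|$, and its *rank* is the least cost of a region containing it. The rank of a non-sink $v$ is that of $\{v\}$. Ranks can be computed by maximum flow.

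A region is *important* if every region properly containing it has larger cost. A *hull* of $R$ is an inclusion-maximal region among those of least cost containing $R$. A hull is important, and it is adjacent to every sink in $N(R)$. For a region $F$ of $G$, we let $G\langle F\rangle$ be the subgraph induced by $N[F]$, with $N(F)$ as its sinks. Its important regions have cost at most $|N(F)|$.

The first lemma is the bound on important separators, applied with a new vertex adjacent to all sinks.

**Lemma 7 ([5, 14]).** *Every vertex lies in at most $4^j$ important regions of cost at most $j$. They can be listed in $4^jn^{O(1)}$ time.*

The next lemma uses the description of closest sets by disjoint paths, as in Kratsch and Wahlström [11].

**Lemma 8.** *Let $M$ be an important region. There is a set $\Gamma$ of at most $2|N(M)|$ sinks, including all sinks in $N(M)$, such that every region $R\supsetneq M$ has more than $|N(M)|$ neighbours that are non-sinks or belong to $\Gamma$.*

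**Proof.** Let $B=N(M)$. As $M$ is important, $B$ is the unique smallest set separating $B$ from the sinks in $G-M$. By Menger's theorem there are $|B|$ disjoint paths from $B$ to the sinks, each containing only one sink. For each non-sink $u\in B$, giving $u$ capacity 2 raises the minimum cut. One augmentation then gives $|B|+1$ such paths, disjoint except at $u$, that end at the previous sinks and one more. Let $\Gamma$ consist of all sinks used. A region $R\supsetneq M$ contains some $u\in B$, and the paths for $u$ meet $N(R)$ in $|B|+1$ distinct vertices. ∎

**Lemma 9 (Harris [10]).** *If $E_1,\ldots,E_m$ are decreasing events of independent Boolean variables, then $\Pr[\bigcap_i E_i]\ge\prod_i\Pr[E_i]$.*

**Lemma 10 ([9, 15]).** *In $4^kn^{O(1)}$ time we can find, if they exist, at most $k$ variables of a 2-CNF formula whose removal, together with all clauses containing them, leaves a satisfiable formula.*

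## 3 Shadow Removal

It suffices to find a constant fraction of $X$, as repetition then has geometrically decreasing cost.

**Lemma 11.** *There is a constant $\gamma>0$ such that, given a rooted graph $G$ and $k\ge1$, we can sample in $2^{O(k)}n^{O(1)}$ time a set $A$ with the following property. For every closest set $X$ of size at most $k$, with probability $2^{-O(k)}$ the set $A$ contains at least $\gamma|X|$ vertices of $X$ and only $O(k)$ vertices of its shadow.*

The idea is to guess regions in decreasing order of cost and to delete the vertices of $X$ next to them. A vertex shared by many regions, as in Example 1, is then paid for only once. The algorithm also deletes an unbounded number of vertices outside $X$. We make these deletions harmless by creating sinks much more often. For the analysis we fix a *schedule* of correct guesses that depends only on $G$ and $X$, and show that the algorithm follows it with probability $2^{-O(k)}$.

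**Proof.** Let $s_t=(k+1)/100^t$, and let $L$ be least with $6s_L<1$. Then $L-t+1\le 3+s_t$ for $0\le t\le L$, and $\sum_{t=0}^L2^{-s_t}=O(1)$. Put $p=2^{-10000}$ and $q_t=p^{1+s_t}$.

**The algorithm.** Colour each vertex *red* with probability $p$. Let $H_0=G$ and $A=\emptyset$. For $t=0,\ldots,L$, step $t$ is as follows. All random choices are independent.

1. A *candidate* is an important region of $H_t$ of cost at most $12s_t$ that is not properly contained in a region of cost at most $6s_t$. For each candidate $F$ and each $t'\in\{t,\ldots,L\}$, *book* $F$ *for step* $t'$ with probability $q_t$.
2. For each $F$ just booked, consider the important regions of $H_t\langle F\rangle$ whose neighbours are all red. *Pick* each inclusion-maximal one with probability $q_t$, and add the neighbours of the picked regions to $A$.
3. *Flip* every non-sink of $H_t$ that has rank greater than $3s_t$, or that lies in $N_G(F)$ for a set $F$ booked for step $t$. A flipped vertex is added to $A$. If it is red, then it is deleted with probability $p$ and *spared* (left unchanged) with probability $p$. In every other case it becomes a sink.
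4. Remove the remaining vertices of the sets booked for step $t$. The result is $H_{t+1}$.

Testing neighbourhoods against a random colouring is an idea used in [8]. The running time follows from Lemma 7.

**The schedule.** Fix $X$. A vertex is *dark* if it is in the shadow of $X$, and *plain* if it is neither dark nor in $X$. No dark vertex has a plain neighbour.

We define nested induced subgraphs $G=G_0\supseteq G_1\supseteq\cdots\supseteq G_{L+1}$, whose sinks are all plain. We write $N_t$ for neighbourhoods in $G_t$. A *piece* of $G_t$ is a component of the subgraph induced by its dark vertices. Let $\mathcal M_t$ be the family of inclusion-maximal regions of $G_t$ of cost at most $12s_t$. Its members have *level* $t$.

Each vertex of $X$ is *active* until it is *deleted* or *enclosed*. To *select* a set $M\in\mathcal M_i$ means the following:

- the active vertices of $M$ are enclosed;
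- the active vertices of $N_i(M)$ are deleted;
- the plain vertices of $N_i(M)$ become sinks;
- the dark vertices of $N_i(M)$ are labelled as *tokens*.

Step $t$ of the schedule applies Rule 0, and then applies Rules 1–4 for as long as possible.

▶ **Rule 0.** *Delete every vertex of $X$ that has rank greater than $6s_t$ in $G_t$.*

▶ **Rule 1.** *Select $M\in\mathcal M_t$ if it has at least $s_{t+1}$ active neighbours.*

▶ **Rule 2.** *Select $M\in\mathcal M_t$ if it contains a piece $D$ of $G_t$ with at least $s_{t+1}$ active neighbours.*

▶ **Rule 3.** *Select $M\in\mathcal M_i$, where $i\le t$, if it contains at least $s_{i+1}$ deleted vertices that lie in no selected set.*

▶ **Rule 4.** *Select $M\in\mathcal M_t$ if it contains at least $24s_t$ tokens that lie in no selected set.*

No set can be selected twice. We obtain $G_{t+1}$ from $G_t$ by installing the new sinks and removing the deleted vertices and the selected sets. By construction:

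$(\ast)$ A vertex of $G_t$ that is adjacent in $G$ to a set selected before step $t$ is a sink or a token.

▶ **Claim 1.**
*(a) A region $R$ of $G_t$ that meets $X$ has more than $|X\cap R|$ plain neighbours in $G_t$.*
*(b) Every piece of $G_t$ has cost less than $s_t$.*
*(c) No vertex is active after step $L$.*
*(d) If $M\in\mathcal M_t$, then every component $C$ of the dark part of $M$ is important in $G_t\langle M\rangle$.*

For (a), add to $R$ every piece of $G$ that meets $N_G[R]$. As $X$ is closest, $R$ has more than $|X\cap R|$ plain neighbours in $G$. By $(\ast)$, none of them has been removed. Part (b) holds for $t=0$. If it holds for $t$, then each piece lies in a member of $\mathcal M_t$, and Rule 2 gives (b) for $t+1$. Part (c) follows from (a) and Rule 0. For (d), let $C\subsetneq R\subseteq M$ be a region. The neighbours of $C$ inside $R$ belong to $X$, and by (a) they are outnumbered by the plain neighbours of $R$. ⋄

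A vertex of $X$ is *found* if it is deleted, or is one of the active neighbours of $D$ in an application of Rule 2. Let $f$ be the number of found vertices. Let $S$ be the sum of $1+s_i$ over all selected sets, where $i$ is the level of the set.

▶ **Claim 2.** *The number of tokens, $S$ and $|X|$ are all $O(f)$.*

An application of Rule 1, 2 or 3 at level $i$ counts at least $\max(1,s_i/100)$ found vertices. A vertex is counted at most once by Rules 1 and 2, and at most once by Rule 3. These rules therefore contribute $O(f)$ to $S$ and create $O(f)$ tokens. Rule 4 uses up at least $\max(1,24s_t)$ tokens and creates at most $12s_t$. So it creates at most half of all tokens, and it also contributes $O(f)$ to $S$. Finally, by Claim 1(a) and (c), $|X|\le f+12S$. ⋄

The next claim says that a cheap region was also cheap at all earlier scales.

▶ **Claim 3.** *Let $R$ be a region of $G_t$ that contains no token at the start of step $t$. If $i\le t$ and $|N_t(R)|\le s_i$, then $|N_i(R)|\le3s_i$.*

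We use induction on $i$, and may assume that $i<t$. Let $\Delta=N_i(R)\setminus N_t(R)$. By $(\ast)$, the vertices of $\Delta$ lie in no set selected before step $t$, so they were deleted in steps $i,\ldots,t-1$. If $i=0$, then $|\Delta|\le k<s_0$. Otherwise $|N_{i-1}(R)|\le3s_{i-1}$, so $R$ lies in some $M\in\mathcal M_{i-1}$. Rule 1 does not apply to $M$ at the end of step $i-1$, so $|\Delta\setminus M|<s_i$. Rule 3 does not apply to $M$ at the end of step $t-1$, so $|\Delta\cap M|<s_i$. ⋄

The algorithm flips vertices of rank above $3s_t$, whereas Rule 0 requires rank above $6s_t$. The difference rarely matters.

▶ **Claim 4.** *There are $O(k)$ pairs $(x,t)$ such that $x\in X\cap V(G_t)$ and $x$ has rank greater than $3s_{t-1}$ in $G_{t-1}$.*

At most $k$ of these pairs have $x$ deleted by Rule 0 in step $t$. Fix $t$, and let $Y$ be the set of vertices in the other pairs. By Claim 2, it suffices to show that at least $|Y|$ tokens are removed in step $t$.

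We work in $G_t$. Each $x\in Y$ has a hull $R_x$ of cost at most $6s_t$, and $|X\cap N[R_x]|\le6s_t$ by Claim 1(a). A digraph of maximum out-degree $d$ is $(2d+1)$-colourable. Hence some $Y'\subseteq Y$ with $|Y'|\ge|Y|/(12s_t)$ satisfies $N[R_x]\cap Y'=\{x\}$ for all $x\in Y'$.

For $x\in Y'$, choose a sink-free set $U_x\ni x$ with $N[U_x]\cap Y'=\{x\}$, first minimizing $|N(U_x)|$ and then $|U_x|$. This is a region of cost at most $6s_t$. As in the isolating cuts lemma [12], these regions are pairwise disjoint: by (2), the set $U_x\setminus N[U_y]$ is also a minimizer for $x$, so it equals $U_x$.

Each $U_x$ contains more than $94s_t$ tokens at the start of step $t$. Otherwise, the component of $x$ in $U_x$ minus its tokens would have cost at most $100s_t=s_{t-1}$, and Claim 3 would contradict $x\in Y$. As $U_x$ lies in a member of $\mathcal M_t$, Rule 4 leaves fewer than $24s_t$ of these tokens. So at least $70s_t|Y'|\ge|Y|$ tokens are removed. ⋄

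**Good runs.** The following objects depend only on the schedule.

- Choose a vertex $v_M$ in each selected set $M$, and let $\Omega$ consist of $X$ and these vertices. The *anchors* are the pairs $(v_M,i)$, where $i$ is the level of $M$, and the pairs $(x,t)$ with $x$ deleted by Rule 0 in step $t$. By Claim 2, $|\Omega|$ and the number of anchors are $O(k)$.
- Let $V_t$ be the union of $\Omega$ and all sets $N_{t'}(E)$, where $t\le t'\le L$ and $E$ is an important region of $G_{t'}$ that meets $\Omega$ and has cost at most $6s_t$.
- For a selected set $M$ of level $i$, let $\Theta_M$ be the union of all regions of $G_i$ that contain $M$ and have cost at most $24s_i$. Let $\Gamma_M$ be given by Lemma 8 for $M$ in $G_i$, with all vertices outside $\Theta_M$ regarded as sinks.

A plain vertex is *lost in step* $t$ if it is flipped for the first time in step $t$ and does not become a sink. Lost vertices are red. A run is *good* if the colouring satisfies (E1) and every step $t$ satisfies (E2)–(E5).

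**(E1)** All tokens and all vertices of $X$ are red. No plain vertex of any $\Gamma_M$ is red. For each anchor $(v,t)$, every important region $E\ni v$ of $G_t$ has at most $|N_t(E)|/2$ red plain neighbours. If Rule 2 is applied to $M$ and $D$ in step $t$, then every important region of $G_t\langle M\rangle$ containing $D$ has fewer than $s_{t+1}/2$ red plain neighbours.

**(E2)** Each selected set of level $t$ is booked for the step in which it is selected. Every other booking made in step $t$ is of a set disjoint from $V_t$. We call these other sets *stray*.

**(E3)** Let $M$ be a selected set of level $t$. If it is selected by Rule 2 for the piece $D$, then one prescribed maximal region containing $D$ is picked in $H_t\langle M\rangle$. Apart from this, no region meeting $X$ is picked in $H_t\langle M\rangle$.

**(E4)** A flipped vertex of $X$ is spared if it belongs to $G_{t+1}$, and is deleted otherwise. Flipped dark vertices are spared.

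**(E5)** For each anchor $(v,t')$ with $t'>t$, form $G_{t'}^{\,t}$ from $G_{t'}$ by deleting the vertices lost before step $t$ and turning the plain vertices first flipped in step $t$ into sinks. No important region of $G_{t'}^{\,t}$ that contains $v$ and has cost $j\ge s_t/8$ has $j/2$ or more neighbours lost in step $t$.

We show by induction that a run that is good before step $t$ satisfies the following at the start of step $t$.

**(I1)** $H_t$ is an induced subgraph of $G_t$ that contains $X\cap V(G_t)$. Its sinks are plain. Every sink of $G_t$ in $H_t$ is lost or is a sink of $H_t$.

**(I2)** Each piece of $G_t$ is contained in $H_t$, or is a component of $G_t$ disjoint from $V(H_t)\cup\Omega$.

**(I3)** If $t\le t'\le L$ and $E$ is a region of $G_{t'}$ that meets $\Omega$ and has cost at most $50s_t$, then no plain vertex of $E$ has been flipped or removed.

**(I4)** A stray set booked in step $i<t$ is plain or is a piece of $G_i$. It has no neighbour in $X\cap V(G_{i+1})$.

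These statements are trivial for $t=0$. Together, (I1)–(I3) imply:

$(\dagger)$ A region of $G_t$ that meets $\Omega$ and has cost at most $50s_t$ is a region of $H_t$, where its cost is no larger.

In Claims 5–7 we assume that the run is good before step $t$ and that (I1)–(I4) hold up to time $t$.

▶ **Claim 5.** *Let $(v,t)$ be an anchor, and let $R\ni v$ be a region of $H_t$ of cost $b\le12s_t$. Let $R^\circ$ be the component of $v$ in $R$ minus the lost vertices. Then $R^\circ$ is a region of $G_t$ of rank at most $2b$, and every vertex of $N_t(R^\circ)$ is lost or belongs to $N_{H_t}(R)$.*

The vertex $v$ is not lost, as it is in $X$ or in a region covered by (I3). The set $R^\circ$ contains no flipped plain vertex, and it is a region of $G_t$ by (I1).

Let $u\in N_t(R^\circ)$ be not lost. Then $u\notin R$, so we need only show that $u$ is in $H_t$. If $u$ is not plain, this follows from (I1) and (I2). If $u$ is plain and missing, then it was removed with a stray set. Its neighbour in $R^\circ$ is then a flipped plain vertex or a vertex of $X$. The first is impossible, and the second contradicts (I4).

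For $i\le t$, let $b_i$ be $b$ plus the number of vertices of $N_t(R^\circ)$ lost in steps $i,\ldots,t-1$. We first show by downward induction that
$$b_i\le s_i/4\qquad\text{for } i<t.\tag{3}$$
We have $b_{i+1}\le12s_{i+1}\le s_i/8$. Let $d=b_i-b_{i+1}$. In $G_t^{\,i}$, the region $R^\circ$ has cost at most $b_i$, and its $d$ neighbours lost in step $i$ are sinks. So they are neighbours of its hull, whose cost $j$ satisfies $d\le j\le d+s_i/8$. If $d\ge s_i/8$, this violates (E5) in step $i$. This proves (3).

Now let $E$ be a hull of $R^\circ$ in $G_t$, and let $j$ be its cost. We show by upward induction that $j\le2b_i$ for all $i\le t$. Certainly $j\le b_0$. If $i<t$ and $j\le2b_i$, then $j\le50s_{i+1}$ by (3). By (I3) at time $i+1$, no vertex of $E$ was lost in steps $0,\ldots,i$. The neighbours of $R^\circ$ lost in these steps are therefore red plain neighbours of $E$. By (E1), there are at most $j/2$ of them. Thus $j\le|N_t(R^\circ)|\le j/2+b_{i+1}$, which completes the induction. Finally, $b_t=b$. ⋄

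▶ **Claim 6.** *A vertex deleted by Rule 0 in step $t$ has rank greater than $3s_t$ in $H_t$. A selected set $M$ of level $t$ is a candidate in step $t$, and $H_t\langle M\rangle=G_t\langle M\rangle$.*

The first statement follows directly from Claim 5. By $(\dagger)$, $M$ is a region of $H_t$. By (I3) and (E1), no vertex of $\Theta_M\cup\Gamma_M$ is lost. This set contains $N_t(M)$, so Claim 5 gives $N_{H_t}(M)=N_t(M)$.

Let $R\supsetneq M$ be a region of $H_t$ of cost $b\le12s_t$. Then $R^\circ\supsetneq M$, and $R^\circ$ has rank at most $2b$ in $G_t$. The maximality of $M$ gives $b>6s_t$. Moreover $R^\circ\subseteq\Theta_M$, so $R^\circ$ has more than $|N_t(M)|$ neighbours in $\Theta_M\cup\Gamma_M$. They all belong to $N_{H_t}(R)$, so $b>|N_t(M)|$. Hence $M$ is a candidate. ⋄

▶ **Claim 7.** *If step $t$ is good, then (I1)–(I4) hold at time $t+1$. For (I4), only (E2) is needed.*

*(I4).* Let $F$ be a stray set booked in step $t$. It avoids $X$, so it is plain or dark. If it is dark, then it lies in a piece. By (I2) and Claim 1(b), this piece is a region of $H_t$ of cost less than $s_t$, so it equals the candidate $F$. Suppose that $F$ has a neighbour $x\in X\cap V(G_{t+1})$. By Rule 0, a hull $E$ of $x$ in $G_t$ has cost at most $6s_t$. As $F$ avoids $N_t(E)\cup\{x\}\subseteq V_t$, we have $F\subsetneq E$. By $(\dagger)$, $F$ is not a candidate, a contradiction.

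*(I3).* Let $t'>t$, and let $E$ be a region of $G_{t'}$ that meets $\Omega$ and has cost at most $50s_{t+1}=s_t/2$. By passing to a hull, we may assume that $E$ is important. Let $Q$ be a component of the plain part of $E$. By Claim 1(a),
$$|N_{t'}(Q)|\le|N_{t'}(E)|+|X\cap E|\le s_t.$$
By Claim 3 and (I3), for every $i\le t$ the set $Q$ is a region of $H_i$ of cost at most $3s_i$. So no vertex of $Q$ is flipped because of its rank. By $(\ast)$, $N_G[Q]$ avoids all sets selected up to step $t$.

Suppose that a stray set $F$, booked in step $i\le t$, meets $N_G[Q]$. As $N_G(Q)\subseteq X\cup N_{t'}(E)\subseteq V_i$, we have $F\subseteq Q$. Since $F$ was a candidate, $F=Q$. Then $Q$ avoids $\Omega$, so $Q\ne E$, and $Q$ has a neighbour in $X\cap E$. This contradicts (I4).

*(I1) and (I2).* Every vertex that the schedule deletes in step $t$ is flipped, by Claim 6 and (E2), and is then deleted, by (E4). The sets selected in step $t$ are removed and their non-sink neighbours are flipped. By (E4), no other vertex of $X$ and no dark vertex is deleted or made a sink, unless it is removed anyway. Stray sets avoid $\Omega\supseteq X$. By (I4), a dark stray set meets $G_{t+1}$ in a union of components. ⋄

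**The probability of a good run.** We bound the probability of each requirement, conditional on all earlier ones.

*(E1).* The requirements on individual vertices hold with probability $p^{O(k)}$, by Claim 2. By Lemma 7, the requirement for an anchor fails with probability at most $\sum_{j\ge1}4^j2^jp^{j/2}\le1/2$. With $m=\lceil s_{t+1}/2\rceil$, the requirement for Rule 2 fails with probability at most $8^{12s_t}p^m\le(2^{7200}p)^m\le1/2$. All requirements on plain vertices are decreasing in the set of red vertices. Lemma 9 gives probability $2^{-O(k)}$.

*(E2).* By Claim 6, the required bookings are possible, and over all steps they have probability $p^S$. By Lemma 7, the number of forbidden bookings in step $t$ is at most
$$|\Omega|\bigl(1+(3+s_t)\,6s_t\,4^{6s_t}\bigr)\,4^{12s_t}(3+s_t)\le|\Omega|\,2^{100(1+s_t)}.$$
None of them is made with probability at least $4^{-|\Omega|2^{-s_t}}$. The product over $t$ is $2^{-O(k)}$.

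*(E3).* A maximal region containing $D$ exists by Claim 1(d), since $N_t(D)\subseteq X$ is red. At most $12s_t4^{12s_t}$ regions are forbidden. So the requirement for $M$ holds with probability at least $q_t/2$, and the product over all $M$ is $2^{-O(k)}$.

*(E4).* Each prescribed outcome has probability $p$, so we count the relevant flips. By Claim 1(b), (I2) and (I4), a dark vertex is flipped only as a neighbour of a selected set. This happens at most $12S$ times. There are at most $k$ deletions. By $(\ast)$ and (I4), a vertex of $X\cap V(G_{t+1})$ is flipped in step $t$ only if its rank in $H_t$ exceeds $3s_t$. By $(\dagger)$, its rank in $G_t$ then exceeds $3s_t$ too. By Claim 4, this happens $O(k)$ times.

*(E5).* The graph $G_{t'}^{\,t}$ is determined before the outcomes of the flips in step $t$. Vertices are lost independently, each with probability at most $2p$. So the requirement for one anchor fails with probability at most
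$$\sum_{j\ge\lceil s_t/8\rceil}4^j2^j(2p)^{j/2}\le2^{-1-s_t}.$$
By Lemma 9, step $t$ satisfies (E5) with probability at least $(1-2^{-1-s_t})^{O(k)}$. The product over $t$ is $2^{-O(k)}$.

**The output of a good run.** Every vertex deleted by the schedule is flipped, so it belongs to $A$. Consider an application of Rule 2 in step $t$, and let $E\supseteq D$ be the prescribed region. All its neighbours are red, so $|X\cap E|<s_{t+1}/2$ by (E1) and Claim 1(a). Hence at least half of the active neighbours of $D$ lie in $N_t(E)\subseteq A$. Different applications count different vertices, so $|A\cap X|\ge f/3$. By Claim 2, this is at least $\gamma|X|$ for a constant $\gamma>0$.

It remains to count the dark vertices of $A$. Flips and prescribed regions contribute $O(k)$. Every other picked region avoids $X$, and if it is plain then it has no dark neighbour. Suppose that it is dark. If it was picked in a stray set, then that set is a piece with a red neighbourhood, so by maximality the region is the whole piece. If it was picked in a selected set $M$, then by Claim 1(d), (E1) and maximality it is a component of the dark part of $M$. In both cases its dark neighbours, if any, are tokens, of which there are $O(k)$. ∎

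**Proof of Theorem 4.** If $k=0$, return $\emptyset$. Otherwise sample $A$ by Lemma 11. Independently, each vertex of $A$ is ignored, made a sink or deleted, with probability $1/3$ each. Put the vertices that are not ignored in $J$, and recurse on the new rooted graph with parameter $\lfloor(1-\gamma)k\rfloor$.

With probability $2^{-O(k)}$, the set $A$ is as in Lemma 11, its dark vertices are ignored and $A\cap X$ is deleted. Now reveal which other vertices are ignored. The set $X'=X\setminus A$ is closest in $G-(A\cap X)$ when the remaining non-ignored vertices are regarded as additional sinks.

A set is closest exactly when a new vertex adjacent to it forms an important region. So Lemma 8 gives at most $2k$ sinks such that $X'$ stays closest when any of the other sinks are deleted. With probability at least $4^{-k}$, none of these $2k$ sinks is deleted. The shadow of $X$ is then contained in the shadow of $X'$, and $|X'|\le(1-\gamma)k$. The parameters of all calls sum to at most $k/\gamma$, so they all succeed with probability $2^{-O(k)}$. ∎

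## 4 Parameterized Complexity

Let $W$ be a set of *terminals*, and let $X\subseteq V(G)\setminus W$. The *class* of a vertex outside $X$ is its component in $G-X$. We use three operations:

- deleting a non-terminal, which is *faithful* if the vertex is in $X$;
- turning a vertex into a terminal, which is faithful if it is not in $X$;
- identifying several vertices into one terminal, which is faithful if they have the same class.

We write $G$, $W$ and $X$ for the current graph, terminals and remaining part of $X$.

**Lemma 12.** *There is a randomized polynomial-time algorithm that applies these operations to $(G,W)$ and has the following property. For every $X\subseteq V(G)\setminus W$ of size at most $k$, with probability $2^{-O(k+|W|)}$ all operations are faithful, the final terminals have distinct classes, and every final component of $G-W$ has at most two neighbours.*

As in [5, 8], we branch on furthest minimum cuts. The saving comes from asking only yes/no questions, and never asking for the name of a class.

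**Proof.** We describe a procedure that asks $O(k+|W|)$ questions when it receives true answers. The algorithm answers by tossing coins, and stops if it exceeds this bound or meets an inconsistency. Adjacent terminals are always identified at once.

While some component $C$ of $G-W$ has at least three neighbours, take three of them and ask which pairs share a class. If two do, identify them. Otherwise, ask which of the three to *grow*. The analysis below specifies the answer.

**Growing a terminal $y$.** We work in the graph induced by $N[C]$. We maintain a set $B\ni y$ inside the class of $y$, and a set $Z\subseteq C$ of *marked* vertices outside that class. The *targets* are the marked vertices and the terminals outside $B$.

We also maintain a family $\mathcal P$ of paths from $B$ to the targets. Their inner vertices are neither targets nor in $B$, and no two paths share a vertex of $C\setminus B$. No path ends in the class of $y$, and every marked vertex is the end of a path. Initially $B=\{y\}$, and $Z$ and $\mathcal P$ are empty.

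A *side* is a set $R\supseteq B$ that contains no target and has no terminal in $N(R)$. We repeatedly apply the first case that holds.

▶ **Case 1.** *A terminal outside $B$ is adjacent to $B$.* Add it to $B$.

▶ **Case 2.** *$\mathcal P$ is not a maximum flow from $B$ to the targets.* An augmentation keeps all ends at targets and adds one, necessarily at a terminal $z$. Ask whether $z$ is in the class of $y$. If so, add $z$ to $B$ and keep $\mathcal P$. If not, perform the augmentation.

▶ **Case 3.** *$\mathcal P$ is a maximum flow.* By Menger's theorem and (1), there is a unique largest side $R$ with $|N(R)|=|\mathcal P|$. If $N(R)\subseteq Z$, stop. Otherwise take $u\in N(R)\setminus Z$ and ask whether it is in the class of $y$. If so, add $u$ to $B$ and shorten its path to start at $u$. If not, mark $u$ and shorten its path to end at $u$.

By (1), the side $R$ only grows from one occurrence of Case 3 to the next, so $Z\subseteq N(R)$. Each path meets $N(R)$ exactly once. Thus marking $u$ does not take a path away from another marked vertex.

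At the end, $Z=N(R)$ is the set of ends of $\mathcal P$. Let $\lambda=|Z|$, which is positive because $C$ is connected and has a neighbour outside the class of $y$. Ask which vertices of $Z$ are in $X$. Delete these, turn the others into terminals, and identify $B$ into one terminal.

Let $\mu$ be the number of terminals that were added to $B$. Cases 1 and 2 occur $\lambda+\mu$ times. As $R$ is largest, every positive answer in Case 3 is followed by one of them. So growing $y$ takes at most $4(\lambda+\mu)$ questions.

**Counting the questions.** In the analysis, each component of $G-W$ carries an ordered pair $(a,b)$ of classes, initially arbitrary. In $C$ we grow a terminal $y$ whose class $c$ is neither $a$ nor $b$. Afterwards, the new components inside $R$ carry $(c,a)$, and the other new components carry $(a,b)$.

We also keep a family $\mathcal Q$ of paths, initially empty. Each joins two terminals of different classes, and their interiors are disjoint and terminal-free. Each interior meets $X$, so $|\mathcal Q|\le|X|$. A path through a component carrying $(a,b)$ has *value* 5 if its ends are in $a$ and $b$. Otherwise it has value 4 if one end is in $a$, and value 3 if not. Put
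$$\Phi=6|X|-\sum_{Q\in\mathcal Q}\operatorname{value}(Q)\ \ge 0.$$

▶ **Claim.** *After growing $y$, we can update $\mathcal Q$ so that $\Phi$ drops by at least $\lambda$.*

Every path of $\mathcal Q$ through $C$ has an end outside $R$. If it avoids $Z$, then it avoids $R$ and keeps its value. Discard the paths that meet $Z$, and add the paths of $\mathcal P$ that end outside $X$. Each $u\in Z$ then earns 6 if it is deleted, and at least 4 otherwise. We check that each $u$ retains at least 1 after paying for the discarded path through it, if there is one.

A discarded path $Q$ has value at most 5. There is enough if $Q$ has $m\ge2$ marked vertices, as $4m-5\ge m$, or if its only marked vertex is deleted. So let $u\notin X$ be its only marked vertex, and split $Q$ at $u$.

If one half avoids $R$ and has ends in different classes, add it to $\mathcal Q$. Then $u$ retains at least $4+3-5$. Otherwise, one half starts in $B$, and $u$ has the class $d$ of the other end of $Q$. If $d=a$, then $Q$ had value 4 and the new path has value 5. If $d\ne a$, then these values are 3 and 4. ⋄

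Growing $y$ therefore lowers $2\Phi+|W|$ by at least $\lambda+\mu$, and identifying two terminals lowers it by 1. It is non-negative and starts at no more than $12k+|W|$. This bounds both the number of questions and the final number of terminals by $O(k+|W|)$.

Finally, for each component that still has two neighbours when its turn comes, ask whether they share a class, and identify them if so. A positive answer removes a terminal. A negative answer means that the component meets $X$, so there are at most $k$ of them. Afterwards no path in $G-X$ joins two terminals. ∎

**Proof of Theorem 5.** By iterative compression [15, 16], it suffices to solve at most $n$ instances in which a multicut $W_0$ of size at most $k+1$ is given. We describe a trial that takes $2^{O(k)}n^{O(1)}$ time and, if there is a multicut $X_0$ of size at most $k$, finds one with probability $2^{-O(k)}$. Repeating it $2^{O(k)}\log n$ times and checking each output proves the theorem.

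Guess $X_0\cap W_0$, delete it, and apply Lemma 12 with $W=W_0\setminus X_0$. Identified vertices pass on their requests. Each deletion lowers $k$ by 1 and discards the requests at that vertex. Suppose that these steps succeed. Then $W$ is still a multicut, and every multicut disjoint from $W$ extends, by the deleted vertices, to a multicut of the input.

Call a multicut a *solution* if it avoids $W$ and separates all terminals from each other. A solution of size at most $k$ exists. Choose a smallest solution $X$ for which the set $U$ of vertices reachable from $W$ in $G-X$ is minimal. Every path that a solution must hit meets both $X$ and $W$. Hence every set $X'\subseteq V(G)\setminus W$ that hits all $X$–$W$ paths is a solution, and it leaves only vertices of $U$ reachable. In particular $X=N(U)$, and $X$ is the only such set of size at most $|X|$.

Replace each terminal by $k+1$ twin sinks, and let $R$ be a sink-free set that meets $X$. If $R$ is adjacent to a sink, then $|N(R)\setminus X|>k$. Otherwise $(X\setminus R)\cup N(R)$ is a set $X'\ne X$ as above, so it is larger than $X$. Thus $X$ is closest. By Theorem 4, with probability $2^{-O(k)}$ we obtain a set $J\supseteq X$ that avoids the shadow of $X$. We undo the twinning and add $W$ to $J$.

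The last step is that of Marx and Razgon [15]. Each vertex of $J$ is to receive a terminal as its label. A terminal is labelled by itself. Any other vertex must be labelled by a neighbour of its component in $G-W$. There are at most two choices, so one Boolean variable suffices, with unit clauses excluding missing choices.

Let $P(v)=\{v\}$ for $v\in J$. For $v\notin J$, let $P(v)$ be the neighbourhood of the component of $v$ in $G-J$. For $u,v\in J$ we require:

1. equal labels, if $u$ and $v$ are joined by a path with no inner vertex in $J$;
2. different labels, if $u\in P(s)$ and $v\in P(t)$ for a request $\{s,t\}$, where possibly $u=v$.

Each requirement is a set of clauses on the variables of $u$ and $v$. If we remove the variables of $X$, then the formula is satisfied by labelling each vertex with the unique terminal in its class. So Lemma 10 finds a set $X^*\subseteq J\setminus W$ of at most $k$ variables whose removal makes the formula satisfiable.

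Suppose that a path in $G-X^*$ joins the ends of a request. It meets $W\subseteq J$. Its first and last vertices in $J$ have equal labels by the first requirement, and different labels by the second. This is impossible, so $X^*$ is a multicut. ∎

## 5 Conclusions

We showed that shadow removal in undirected graphs has optimal success probability $2^{-\Theta(k)}$, and that Vertex Multicut, and with it Colourful Components, can be solved in $2^{O(k)}n^{O(1)}$ time. Our algorithm is randomized and the constant in its exponent is very large. Can it be derandomized, and can the base of the exponent be made small?

The proof of Lemma 11 repeatedly uses the fact that a vertex lies in few important regions, which has no direct analogue in directed graphs. Does Theorem 4 hold there as well? This would be a natural route to a single-exponential algorithm for Directed Multiway Cut.
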